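# Cutoff on strange attractors for density dependent Markov jump processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barbour, Brightwell and Luczak proved cutoff for density dependent Markov chains whose fluid limit is attracted to a stable fixed point. We determine how such chains approach equilibrium when the fluid limit is chaotic. For every hyperbolic strange attractor in $\mathbb R^3$ and almost every time change of the flow, there is total variation cutoff from every point of the basin. From a typical point it occurs at time asymptotic to $(1/\lambda_u+1/(2\lambda_s))\log N$, where $\lambda_u$ and $-\lambda_s$ are the nonzero Lyapunov exponents. The window has order $\sqrt{\log N}$ and the profile is Gaussian. We also find the exact profiles for the other two kinds of hyperbolic attractor, sinks and limit cycles.

## 1. Results

### Setting

Let $D\subset\mathbb R^d$ be bounded and open, and let $\mathcal J$ be a finite set generating the group $\mathbb Z^d$. Let $r_J$, $J\in\mathcal J$, be $C^3$ functions that are positive on $\overline D$. The chain $X$ lives on $\mathbb L=N^{-1}\mathbb Z^d$ and jumps from $x\in D$ to $x+J/N$ at rate $Nr_J(x)$. Its behaviour outside $D$ will not matter. Write $P_t$ for its semigroup, $\|\cdot\|$ for total variation distance, and $\Phi$ for the standard normal distribution function. Put
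$$F=\sum_J r_JJ,\qquad Q=\sum_J r_JJJ^{T},\qquad \varepsilon=N^{-1/2},\qquad L=\log(1/\varepsilon).$$

Let $\varphi_t$ be the flow of the drift $F$. Let $\Lambda\subset D$ be a *hyperbolic attractor*: a compact, transitive, uniformly hyperbolic attracting set. Its basin $B$ consists of the points whose orbits stay in $D$ and converge to $\Lambda$. Such a set is a sink, a limit cycle, or neither, in which case we call it *strange*. Strange attractors first occur for $d=3$.

A *quasi-equilibrium* is a sequence of laws $\pi_N$ on $\mathbb L$ such that $\pi_N(K_0)\to1$ for some compact $K_0\subset B$, and $\sup_{t\le N^2}\|\pi_NP_t-\pi_N\|\to0$.

On bounded time intervals, the chain follows the flow to any fixed accuracy outside an event of probability $O(e^{-cN})$ [DN]. It therefore stays near $\Lambda$ for an exponentially long time, and $N^{-3}\int_0^{N^3}P_t(x,\cdot)\,dt$ is a quasi-equilibrium. So is any stationary law concentrated on $K_0$, and so are the truncated equilibria of [BBL]. Below, $\pi_N$ is any quasi-equilibrium.

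### Previous work

For a sink, Barbour, Brightwell and Luczak [BBL] proved cutoff with a window of constant size. Profiles at sinks are known for small-noise diffusions [BJ] and for particular chains; see Goenka and Prodromidis [GP] and the references there. Near a limit cycle, the phase is known to diffuse on the time scale $\varepsilon^{-2}$ [GPS]; see also [BM].

For chaotic dynamics, weak convergence of noisy equilibria to the SRB measure is classical [Ki]. Sharp convergence times are known for linear models, such as the $L^2$ dissipation time of toral automorphisms [FW] and the mixing time of the Chung–Diaconis–Graham chain [EV]. For nonlinear systems there are bounds of logarithmic order: see [FNW] for Anosov maps and Tao and Zworski [TZ] for contact Anosov flows. Iyer, Lu and Nolen [ILN] prove logarithmic mixing for a class of piecewise affine expanding maps, and leave cutoff open even there when the slopes differ.

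To my knowledge, cutoff has not been proved for a noisy flow on any strange attractor, for either jump processes or diffusions.

### The main theorem

Let $d=3$ and let $\Lambda$ be strange, with SRB measure $\mu$ and Lyapunov exponents $\lambda_u>0>-\lambda_s$. Let $\sigma_u^2$ and $\sigma_s^2$ be the asymptotic variances per unit time, under $\mu$, of $\log|D\varphi_t|_{E^u}|$ and $\log|D\varphi_t|_{E^s}|$. Define
$$\tau_N(x)=\inf\{t:|D\varphi_t(x)|\ge\sqrt N\},\qquad t_N(x)=\tau_N(x)+\frac L{\lambda_u}+\frac L{\lambda_s},\qquad \sigma^2=\frac{\sigma_u^2}{\lambda_u^3}+\frac{\sigma_s^2}{\lambda_s^3}.$$

Dividing all rates by a positive function $g$ is a *time change*. It preserves the orbits and the attractor. To give meaning to "almost every $g$", fix an integer $m\ge5$ and let $G$ be the centred stationary Gaussian field on $\mathbb R^3$ with spectral density $(1+|\xi|^2)^{-m}$. Its paths are $C^3$, and its Cameron–Martin space is $H^m(\mathbb R^3)$.

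**Theorem 1.** *Let $\Lambda\subset D\subset\mathbb R^3$ be a strange hyperbolic attractor of a $C^3$ vector field $F_0$. For almost every $G$ such that $g=1+G>0$ on $\overline D$, the following holds for every chain with drift $F=F_0/g$.*

*We have $\sigma>0$, and for each compact $K\subset B$ and each $s\in\mathbb R$,*
$$\sup_{x\in K\cap\mathbb L}\Big|\ \big\|P_{t_N(x)+s\sigma\sqrt L}(x,\cdot)-\pi_N\big\|-\Phi(-s)\ \Big|\longrightarrow0 .$$
*Moreover, $\pi_N$ is within $o(1)$ in total variation of an explicit Gaussian blurring of $\mu$, defined in (3).*

The three terms of $t_N(x)$ correspond to three mechanisms. The noise first grows to macroscopic size along the unstable direction. A further expansion by $\sqrt N$ then creates enough strands to fill the flow direction at resolution $\varepsilon$. Finally, a contraction by $\sqrt N$ erases the memory stored in the stable coordinate.

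**Remarks.**

1. *Entropic time.* For Lebesgue-almost every $x\in B$, rounded to $\mathbb L$, we have $\tau_N(x)\sim L/\lambda_u$. Since $h(\mu)=\lambda_u$ and $\dim\mu=2+\lambda_u/\lambda_s$ [LY],
$$t_N(x)\sim\Big(\frac1{\lambda_u}+\frac1{2\lambda_s}\Big)\log N=\frac{\dim\mu}{h(\mu)}\,\log\sqrt N .$$
This is an analogue of the entropic time of [BCS].

2. *Worst case.* The worst-case distance over $K$ has the same profile around $\max_xt_N(x)$. If $K$ is a neighbourhood of $\Lambda$, this time is asymptotic to $(\chi^{-1}+\lambda_u^{-1}+\lambda_s^{-1})L$, where $\chi$ is the least unstable exponent of an invariant measure on $\Lambda$.

3. *Scope.* Every $C^3$ field is a drift: take $r_{\pm e_i}=\text{const}\pm F_i/2$. Suspending Plykin's attractor gives an open set of fields $F_0$ to which the theorem applies. Some time changes must be excluded, as Section 6 shows. Strange attractors in higher dimensions and singular attractors such as Lorenz's are not treated here.

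The other two kinds of attractor are easier, and we handle them in every dimension. Together, the two theorems cover all hyperbolic attractors in dimension at most three, up to a null set of time changes.

**Theorem 2.** *The following hold uniformly for $x\in\mathbb L$ in compact subsets of $B$.*

*(a) Let $\Lambda=\{z\}$, and let $\Sigma_\infty$ solve $DF(z)\Sigma_\infty+\Sigma_\infty DF(z)^T+Q(z)=0$. For $\sqrt L\le t\le L^2$,*
$$\|P_t(x,\cdot)-\pi_N\|=2\Phi\Big(\tfrac12\sqrt N\,\big|\Sigma_\infty^{-1/2}(\varphi_tx-z)\big|\Big)-1+o(1).$$

*(b) Let $\Lambda$ be a cycle of period $p$, with asymptotic phase $\Theta:B\to\mathbb R/p\mathbb Z$. Let $v>0$ be the time average of $\nabla\Theta^TQ\nabla\Theta$ over the cycle. For $s>0$,*
$$\|P_{sN}(x,\cdot)-\pi_N\|\to f(s):=\|\mathcal N(0,vs)\bmod p-\mathrm{Unif}(\mathbb R/p\mathbb Z)\| .$$
*In particular there is no cutoff.*

### Method

Sections 2–4 replace the chain, in total variation, by the deterministic image of a short segment, blurred at scale $\varepsilon$. Section 5 contains the main estimate: square-root cancellation in the arrival times of the strands of this image. Section 6 turns it into a coupling and proves the matching lower bound.

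The use of measures on unstable curves follows Dolgopyat's standard pairs [Do]. Generic roof functions were used to obtain cancellation by Tsujii [Ts], and Gaussian ones by Gossart [Go].

Throughout, $K\subset B$ is a compact, forward invariant neighbourhood of $\Lambda$. Every compact subset of $B$ lies in such a set. Constants $c,C$ and terms $o(1)$ are uniform over starting points in $K$.

## 2. One step is Gaussian

Let $\mathcal G(y,\Sigma)$ be the law of the point of $\mathbb L$ nearest to $y+\varepsilon\xi$, where $\xi\sim\mathcal N(0,\Sigma)$. The usual comparison of Gaussian laws gives
$$\|\mathcal G(y,\Sigma)-\mathcal G(y',\Sigma')\|\le C\varepsilon^{-1}|\Sigma^{-1/2}(y-y')|+C|\Sigma^{-1/2}(\Sigma'-\Sigma)\Sigma^{-1/2}|.\tag{1}$$
Given $y$ and $\Sigma_0$, put $A_{u,t}=D\varphi_{t-u}(\varphi_uy)$ and
$$\Sigma_t=A_{0,t}\Sigma_0A_{0,t}^T+\int_0^tA_{u,t}Q(\varphi_uy)A_{u,t}^T\,du.\tag{2}$$
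Since $Q\ge cI$, we have $\Sigma_t\ge cI$ for $t\ge1$.

**Lemma 3.** *If $y\in K$, $1\le t\le2$ and $0\le\Sigma_0\le N^{1/10}I$, then*
$$\|\mathcal G(y,\Sigma_0)P_t-\mathcal G(\varphi_ty,\Sigma_t)\|\le CN^{-1/20}.$$

*Proof.* Modify the rates away from $K$ so that, on all of $\mathbb R^d$, they are bounded below and bounded together with their derivatives. By the fluid limit, this has a negligible effect. Put $h=t/\lceil N^{1/10}\rceil$.

Let $\tilde X$ jump by $J/N$ at rate $Nr_J(\varphi_{u-kh}\tilde X_{kh})$ at times $u\in[kh,(k+1)h)$. Given $\tilde X_{kh}$, the deviation $\tilde X_u-\varphi_{u-kh}\tilde X_{kh}$ has mean zero and second moment $O(h/N)$. By Girsanov's formula, the relative entropy of the path law of $\tilde X$ with respect to that of $X$ is at most $CN\cdot h/N$. By Pinsker's inequality, the two laws are within $C\sqrt h$.

A step of $\tilde X$ from $x$, over time $h$, is $N^{-1}\sum_JJ\,\mathrm{Po}(\lambda_J)$, with independent Poisson variables and $\lambda_J\asymp\lambda:=Nh$. Because $\mathcal J$ generates $\mathbb Z^d$, we have $\sum_J(1-\cos\theta\cdot J)\ge c|\theta|^2$ on $[-\pi,\pi]^d$. Fourier inversion shows that the point probabilities of the new position differ by $O(\lambda^{-(d+1)/2})$ from those of
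$$\mathcal G\Big(\varphi_hx,\int_0^hQ(\varphi_ux)\,du\Big).$$
Summing over the points within $\sqrt\lambda\log\lambda$ lattice spacings of the mean bounds the total variation error by $C\lambda^{-1/3}$.

Put $y_k=\varphi_{kh}y$. Let $Z_0\sim\mathcal N(y,\varepsilon^2\Sigma_0)$ and
$$Z_{k+1}=y_{k+1}+D\varphi_h(y_k)(Z_k-y_k)+\mathcal N\Big(0,\ \varepsilon^2\!\int_0^hQ(\varphi_uy_k)\,du\Big).$$
Outside a negligible event, $|Z_k-y_k|\le\varepsilon N^{1/10}$ for all $k$. Suppose this bound holds at step $k$ and that $\tilde X_{kh}$ is the rounding of $Z_k$. By Taylor's formula and (1), we can couple so that $\tilde X_{(k+1)h}$ is the rounding of $Z_{k+1}$, except with probability
$$C\big(\lambda^{-1/3}+\varepsilon N^{1/5}h^{-1/2}+\varepsilon N^{1/10}\big)=O(N^{-1/4}).$$
There are $O(N^{1/10})$ steps. The last $Z_k$ is Gaussian, with mean $\varphi_ty$ and covariance $\varepsilon^2(\Sigma_t+O(h))$. Another use of (1) finishes the proof. ∎

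## 3. Hyperbolic preliminaries

In Sections 3–6, $d=3$ and $\Lambda$ is strange. We use the following standard facts; see [BR, FH, Do] for (H1)–(H4).

**(H1) Stable foliation.** The basin is foliated by strong stable curves, whose direction $e^s$ is Hölder on $K$. Flowing them gives the weak stable surfaces, tangent to $E^{cs}=\mathrm{span}(e^s,F)$. Put $e^{-S(y,t)}=|D\varphi_t(y)e^s|$, and let $e^{U(y,t)}$ be the norm of the map induced by $D\varphi_t(y)$ on $\mathbb R^3/E^{cs}$. Both $U$ and $S$ are integrals of Hölder functions along the orbit, and both lie in $[ct-C,Ct]$.

A vector at angle at least $c$ to $E^{cs}$ is stretched by a factor $\asymp e^{U(y,t)}\asymp|D\varphi_t(y)|$. Its angle to $E^{cs}$ stays bounded below, and its direction approaches the unstable direction $e^u$ uniformly as $t\to\infty$. A strong stable arc in $K$ through $y$, of bounded length, shrinks by a factor $\asymp e^{-S(y,t)}$.

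**(H2) Distortion.** If $|y-y'|e^{U(y,t)}=O(1)$, then the increments of $U$ and $S$ over any subinterval of $[0,t]$ differ by $O(1)$ for $y$ and $y'$.

A *u-curve* is a $C^2$ curve near $\Lambda$, with bounded curvature and with angle to $E^{cs}$ bounded below. A *standard measure* is a probability measure on a u-curve whose density in arclength has Lipschitz logarithm. Forward images of u-curves and standard measures are again such, with bounds uniform in time.

**(H3) Holonomy.** For some $\beta\in(0,1)$, sliding along local weak stable surfaces from one u-curve to another is a $C^{1+\beta}$ diffeomorphism onto its image, with uniform bounds.

**(H4) Product structure.** The attractor is covered by finitely many open boxes $O_i$, with continuous maps $p_i:O_i\to\Gamma_i\times(-\delta_i,\delta_i)$. Here $\Gamma_i$ is an unstable arc, and $p_i(y)=(x,\theta)$ means that $\varphi_\theta y$ lies on the local strong stable curve of $x$. The measure $(p_i)_*(\mu|_{O_i})$ has a bounded, almost everywhere positive density.

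**(H5) Statistics.** The measure $\mu$ is ergodic. It is mixing unless the periods of all closed orbits lie in a discrete subgroup of $\mathbb R$ [Bo, BR]. The pair $(U,S)$ has means $(\lambda_u,\lambda_s)$ and asymptotic variances $(\sigma_u^2,\sigma_s^2)$ per unit time. It satisfies the functional central limit theorem under $\mu$ [MN], and hence under every probability measure absolutely continuous with respect to $\mu$ [Zw]. If $\sigma_u=0$, all closed orbits have the same unstable exponent [PP].

Write $y\approx y'$ if $y$ and $y'$ are joined by a strong stable arc in $K$ of length at most $C$. The letter $\zeta$ denotes a standard normal variable independent of the point it accompanies. Negative flow times arise only on events that we discard.

**Lemma 4.** *Fix $\delta>0$. The following hold uniformly over standard measures on u-curves of length at least $\delta$. Let $Y$ have such a law.*

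*(a) Time averages of a continuous function along the orbit of $Y$ converge in probability to its $\mu$-mean, and $(U,S)(Y,\cdot)$ satisfies the functional central limit theorem.*

*(b) Suppose $\mu$ is mixing, and fix $\rho,\eta>0$. For $T_0$ large, there is a coupling of $(Y,\zeta)$ with $Z\sim\mu$ such that $\varphi_{T_0+\rho\zeta}Y\approx Z$ with probability at least $1-\eta$.*

*Proof.* Take a continuous partition of unity $(\chi_i)$ near $\Lambda$, subordinate to the boxes, and put $\Pi\nu=((p_i)_*(\chi_i\nu))_i$. Let $\omega$ be uniform on $[0,\delta']$, with $\delta'$ small, and let $\nu$ be the law of $\varphi_\omega Y$.

We claim that all the measures $\Pi(\varphi_t\nu)$, $t\ge0$, have densities in one compact subset of $L^1$. Cut the image curve into arcs of length $\asymp\delta'$. On an arc contributing to box $i$, write $p_i(y)=(x(y),\theta(y))$, so that $p_i(\varphi_\omega y)=(x(y),\theta(y)-\omega)$. The density contributed by this arc is supported on a strip of height $\delta'$ below the graph of $\theta$ over an interval. By (H2) and (H3), the graphs are equicontinuous, and the densities are bounded and equicontinuous on their strips. They therefore form a precompact set in $L^1$. Its closed convex hull is compact, which proves the claim.

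By (H4), we can define a probability density with respect to $\mu$ by
$$h_\nu=\sum_i\mathbf 1_{O_i}\,\frac{d(p_i)_*(\chi_i\nu)}{d(p_i)_*(\mu|_{O_i})}\circ p_i .$$
The map $\Pi\nu\mapsto h_\nu$ is a linear contraction, so the $h_\nu$ lie in a compact subset of $L^1(\mu)$. Matching values of $p_i$ couples $\nu$ and $h_\nu\mu$ on common local strong stable curves. Part (a) now follows from (H5) and the ergodic theorem, with uniformity supplied by compactness.

If $\mu$ is mixing, then $\varphi_t(h_\nu\mu)\to\mu$ weakly, uniformly in $\nu$. The same is then true of $\varphi_t\nu$. By the claim, $\Pi(\varphi_t\nu)\to\Pi\mu$ in $L^1$, uniformly. A maximal coupling of these projections gives (b) with $\omega$ in place of $\rho\zeta$. Finally, approximate the law of $\rho\zeta$ in total variation by a finite mixture of uniform laws on intervals of length $\delta'$. ∎

## 4. From the chain to a deterministic curve

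On $\Lambda$, write $Q^{ss}$ and $Q^{cc}$ for the second and third diagonal entries of $Q$ in the frame $(e^u,e^s,F)$. Put
$$q(y)=\int_0^\infty e^{-2S(\varphi_{-u}y,u)}Q^{ss}(\varphi_{-u}y)\,du,\qquad \Sigma_*=e^u\otimes e^u+q\,e^s\otimes e^s+F\otimes F .$$
Extend $\Sigma_*$ to a continuous positive definite field on $\mathbb R^3$, and define
$$\mathcal G_*(y)=\mathcal G(y,\Sigma_*(y)),\qquad \pi_N^*=\int\mathcal G_*(y)\,\mu(dy).\tag{3}$$

**Proposition 5.** *Fix $\eta>0$ and $C_0$. For each $x\in K\cap\mathbb L$ there are an integer $n$ and a family of straight u-curves $\gamma$, of cardinality bounded in terms of $\eta$, with the following properties. Put $T=\tau_N(x)-n$.*

*(a) We have $n,T\ge cL$, and the lengths satisfy $|\gamma|\asymp\varepsilon^{19/20}$ and $|\varphi_T\gamma|\asymp1$.*

*(b) For $T\le t\le C_0L$, the law $P_{n+t}(x,\cdot)$ is within $\eta+o(1)$ of a mixture over $\gamma$ of the laws*
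$$\mathbb E\,\mathcal G_*(\varphi_{t+\rho\zeta}Y),$$
*where $Y$ is uniform on $\gamma$ and $\rho=\rho(\gamma,t)\in[\varepsilon,\varepsilon L]$ is deterministic.*

*These properties persist if the endpoints of the segments are moved by $O(\varepsilon^2)$.*

*Proof.* **Step 1: linear growth.** Let $n$ be the first integer with $|D\varphi_n(x)|\ge\varepsilon^{-1/20}$. Iterating Lemma 3 from $\Sigma_0=0$ shows that $P_n(x,\cdot)$ is within $o(1)$ of $\mathcal G(\varphi_nx,\Sigma_n)$.

Transport a direction $e$, initially orthogonal to $E^{cs}$, along the orbit. In the frames $(e,e^s,F)$, the derivative of the flow is diagonal. Let $(\xi,W)\in\mathbb R\times\mathbb R^2$ be the coordinates of an $\mathcal N(0,\Sigma_n)$ vector. By (2), $\operatorname{Var}\xi\asymp\varepsilon^{-1/10}$ and $\operatorname{Cov}W\le CLI$. The regression coefficient of $W$ on $\xi$ is therefore $o(1)$. Regressing, and splitting a standard normal off $\xi$, we get
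$$\Sigma_n=(\operatorname{Var}\xi-1)\,e'\otimes e'+\Sigma',\qquad e'=e+o(1),\qquad cI\le\Sigma'\le CLI .$$
A normal law is within $\eta$ of a finite mixture of uniform laws on centred intervals. So $P_n(x,\cdot)$ is within $\eta+o(1)$ of a finite mixture of laws $\mathbb E\,\mathcal G(Y,\Sigma')$, with $Y$ uniform on a segment $\gamma$ through $\varphi_nx$ in direction $e'$. Part (a) follows from (H1) and (H2). By (1), moving the endpoints by $O(\varepsilon^2)$ costs $o(1)$.

**Step 2: absorbing the unstable noise.** Along the orbit of $y\in\gamma$, use the frame $(e,e^s,F)$, where $e$ is now the unit tangent of $\varphi_t\gamma$. Let $H_t(y)$ be the lower $2\times2$ block of (2), started from $\Sigma'$, and let $\bar Q_u$ be the corresponding block of $Q(\varphi_uy)$. Then
$$H_t=D_{0,t}H_0D_{0,t}+\int_0^tD_{u,t}\bar Q_uD_{u,t}\,du,\qquad D_{u,t}=\operatorname{diag}\big(e^{-S(\varphi_uy,t-u)},1\big).\tag{4}$$
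Hence $cI\le H_t\le CLI$. An arc of $\varphi_t\gamma$ of length $\delta$ had length $O(\delta)$ at all earlier times. So $H_t$ is Hölder along $\varphi_t\gamma$, with constant at most $L^C$.

Consider two covariance fields along $\varphi_t\gamma$ that satisfy such bounds and have the same lower block. We claim that the corresponding Gaussian blurrings of $\varphi_tY$ are within $O(N^{-c})$.

Cut the curve into arcs of length $\asymp\varepsilon^{39/40}$. On each arc, freeze the density and the covariances, and replace the arc by a tangent segment. By (1) and (H2), this costs $O(N^{-c})$. The two Gaussian displacements can now be coupled to differ by a vector along the segment, of mean length $O(\varepsilon L)$. Such a shift changes the uniform law on the segment by $O(\varepsilon^{1/40}L)$. This proves the claim.

Now alternate Lemma 3 with the claim, resetting the covariance to $1\oplus H_t$ after each step. There are $O(L)$ steps, so
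$$\big\|\mathbb E\,\mathcal G(Y,\Sigma')P_t-\mathbb E\,\mathcal G(\varphi_tY,1\oplus H_t(Y))\big\|=o(1).$$

**Step 3: the final covariance.** For $t\ge T$, the point $\varphi_tY$ is within $o(1)$ of $\Lambda$, and $e$ is within $o(1)$ of $\pm e^u$. By (4), $H_t^{ss}=q+o(1)$, with $q$ evaluated at a nearest point of $\Lambda$, and $H^{sc}_t=O(1)$.

The entry $H_T^{cc}$ varies by $O(1)$ over $\gamma$, since $|\varphi_u\gamma|\le Ce^{-c(T-u)}$ for $u\le T$. By Lemma 4(a),
$$H_t^{cc}-H_T^{cc}=(t-T)\int Q^{cc}d\mu+o(L)$$
in probability. Thus $H_t^{cc}=V(1+o(1))$ in probability, for a deterministic $V\asymp L$.

By (1), we may replace $1\oplus H_t$ by $\Sigma_*+VF\otimes F$. The second summand is an independent displacement $\rho\zeta F$, with $\rho=\varepsilon\sqrt V$. It differs from flowing for time $\rho\zeta$ by $O(\rho^2\zeta^2)$, which is $o(\varepsilon)$ in probability. A last use of (1) gives (b). ∎

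## 5. Equidistribution in the flow direction

Now $F=F_0/g$ with $g=1+G$. We write $\varphi^0$ for the flow of $F_0$ and $\varphi$ for that of $F$. The two flows have the same weak stable surfaces. Along a given piece of orbit, they induce the same map on $\mathbb R^3/E^{cs}$.

Take two distinct closed orbits in $\Lambda$. Their $\varphi$-periods are the integrals of $g$ over the $\varphi^0$-orbits, and so form a nondegenerate Gaussian pair. Their unstable multipliers do not depend on $g$. Almost surely, the periods are rationally independent and the two unstable exponents differ. By (H5), **almost surely $\mu$ is mixing and $\sigma_u>0$.**

Our aim is to increase the time shift $\rho\zeta$ in Proposition 5 to macroscopic size, one scale at a time. With a constant $M$ to be chosen, put
$$\rho_j=1/j!,\qquad A_j=\log(j^M/\rho_j),\qquad \ell(y,t)=\log|\gamma|+U(y,t)\quad(y\in\gamma).$$

Say that a segment $\gamma$ has property $(\mathrm P_j)$ if the following holds. There is a coupling of two copies $(Y,\zeta)$ and $(Y',\zeta')$, with $Y,Y'$ uniform on $\gamma$, such that with probability at least $1-j^{-2}$ there is a time $s$ with
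$$\varphi_{s+\rho_j\zeta}Y\approx\varphi_{s+\rho_{j+1}\zeta'}Y',\qquad \ell(Y,s)=A_j+O(1),\qquad\ell(Y',s)=A_j+O(1).\tag{5}$$
The constants here may depend on $g$, but not on $j$, $N$ or $\gamma$.

**Proposition 6.** *There is $M$ such that, for almost every $G$ with $g>0$ on $\overline D$, there is $j_0$ with the following property. For large $N$, the segments in Proposition 5 can be chosen to satisfy $(\mathrm P_j)$ for all $j\ge j_0$.*

### Arrival times

Fix a lower bound on angles, a small $\delta_0$, and a small forward invariant neighbourhood of $\Lambda$. Let $\Gamma$ be a finite disjoint union of unstable arcs of $\varphi^0$, chosen so that every u-curve of length $\delta_0$ slides into one of them along weak stable surfaces, moving a distance $O(\delta_0)$. The choices we need may depend on $g$. They can be taken from a countable list, so we may fix them before sampling $G$.

Let $\mathcal S_j$ be the set of straight u-curves of length less than $\delta_0$ with endpoints in $\rho_j^8\mathbb Z^3$. These sets increase with $j$, and $|\mathcal S_j|=e^{O(j\log j)}$.

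Fix $\gamma\in\mathcal S_j$, with $j$ large. Cut it into $\lceil e^{A_j}\rceil$ equal *pieces* $\gamma_a$. Let $t_a$ be the first time at which $\varphi^0_t\gamma_a$ has length $\delta_0$, so that $t_a=O(j\log j)$. Flowing for time $t_a$ and then sliding defines a map $\Psi:\gamma_a\to\Gamma$. There is a time $\theta(y)=t_a+O(\delta_0)$ at which the $\varphi^0$-orbit of $y$ meets the local strong stable curve of $\Psi y$. Define
$$\theta_g(y)=\int_0^{\theta(y)}g(\varphi^0_uy)\,du+\int_0^\infty\big[g(\varphi^0_{\theta(y)+u}y)-g(\varphi^0_u\Psi y)\big]\,du .\tag{6}$$

The first term is the $\varphi$-time needed to reach $\varphi^0_{\theta(y)}y$. The second is the limiting lag between the clocks of two asymptotic orbits. Hence, when $g>0$, we have for the flow $\varphi$
$$\varphi_{\theta_g(y)}y\approx\Psi y,\qquad \ell(y,\theta_g(y))=A_j+O(1).\tag{7}$$
Formula (6) is a continuous linear functional of $g\in C^1$, whether or not $g$ is positive.

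For $x\in\Gamma$, let $y_a$ be the preimage of $x$ in $\gamma_a$, when there is one. Let $w_a=1/(|\gamma||\Psi'(y_a)|)$. By (H2) and (H3),
$$w_a\le Ce^{-A_j},\qquad \sum_aw_a\le C .$$
Neither $y_a$ nor $w_a$ depends on $G$. Put
$$W(x,b)=\sum_aw_ae^{ib\theta_g(y_a)}.$$

**Lemma 7 (square-root cancellation).** *There is $C_1$, depending only on $m$, with the following property. For every $M$, all large $j$, all $\gamma\in\mathcal S_j$, $x\in\Gamma$ and $|b|\ge\rho_j^{-1/2}$,*
$$\big(\mathbb E_G|W(x,b)|^{2k}\big)^{1/k}\le j^{C_1}e^{-A_j},\qquad k=j^2 .$$

*Proof.* Expanding the moment gives
$$\mathbb E_G|W|^{2k}\le\sum_{a_1,\dots,a_k}\ \sum_{a_1',\dots,a'_k}\ \prod_{i=1}^kw_{a_i}w_{a_i'}\ \exp\big(-\tfrac12b^2\operatorname{Var}\Delta(G)\big),\tag{8}$$
where $\Delta(g)=\sum_i[\theta_g(y_{a_i'})-\theta_g(y_{a_i})]$.

Put $\kappa=1/(4m+4)$ and $\delta=\rho_j^\kappa$. Fix $a_1,\dots,a_k$, and let
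$$E=\bigcup_i\{\varphi^0_uy_{a_i}:0\le u\le\theta(y_{a_i})+j^2\}.$$
This is a union of at most $Cj^4$ orbit arcs of length at most $\delta_0$. Call an index $a$ *trapped* if $\varphi^0_uy_a$ lies within $\delta$ of $E$ for all $u\in[0,t_a]$.

*Few indices are trapped.* Let $I\subset\gamma$ be a union of consecutive pieces, and flow it by $\varphi^0$ until its length first equals $\delta_0$. This happens no later than $t_a$, for each piece $\gamma_a\subset I$. The image is a u-curve, so it is uniformly transverse to the orbits. It therefore meets the $\delta$-neighbourhood of each short orbit arc in a set of diameter $O(\delta)$.

By bounded distortion, the trapped points $y_a\in I$ are covered by $Cj^4$ intervals of length $C\delta|I|$. Enlarge each interval to a union of pieces, which adds at most two piece lengths, and repeat.

Start from $I=\gamma$ and perform $R=2/\kappa$ rounds. Since $(C\delta)^R=C^R\rho_j^2\le e^{-A_j}$, each final interval contains $O(1)$ pieces. So at most $Cj^{4R}$ indices are trapped. The terms of (8) in which every $a_i'$ is trapped contribute at most $(Cj^{4R}e^{-A_j})^k$.

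*The other terms are negligible.* Suppose some $a_i'$ is not trapped. Then a point $z$ of its orbit, at a time in $[0,t_{a_i'}]$, is at distance more than $\delta$ from $E$. Take a smooth $\psi\ge0$, supported in the ball $B(z,\delta)$ and equal to $1$ on $B(z,\delta/2)$, with $\operatorname{Lip}\psi\le C/\delta$ and $\|\psi\|_{H^m}\le C\delta^{-m}$. Truncating (6) gives
$$\theta_\psi(y_a)=\int_0^{\theta(y_a)+j^2}\psi(\varphi^0_uy_a)\,du-\int_0^{j^2}\psi(\varphi^0_ux)\,du+O(e^{-cj^2}/\delta).$$

In $\Delta(\psi)$, the integrals along the orbit of $x$ cancel. Those along the unprimed orbits vanish. Those along the primed orbits are nonnegative, and one of them is at least $c\delta$. The errors total $o(\delta)$, because $\delta=e^{-O(j\log j)}$. Thus $\Delta(\psi)\ge c\delta/2$, and
$$\operatorname{Var}\Delta(G)\ge c\,\Delta(\psi)^2/\|\psi\|_{H^m}^2\ge c\,\delta^{2m+2}=c\rho_j^{1/2}.$$
These terms contribute at most $C^k\exp(-c\rho_j^{-1/2})$ to (8). This is less than $e^{-kA_j}$ for large $j$. Take $C_1=4R+1$. ∎

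### Proof of Proposition 6

Take $M=C_1+9$, and first let $\gamma\in\mathcal S_j$. Let $f_\rho$ be the density of $(\Psi Y,\theta_g(Y)-\rho\zeta)$ on $\Gamma\times\mathbb R$. Its Fourier transform in the second variable is $W(x,b)e^{-\rho^2b^2/2}$. Using $|W|\le C$ for $|b|<\rho_j^{-1/2}$, Plancherel's theorem gives
$$\|f_{\rho_j}-f_{\rho_{j+1}}\|_{L^2}^2\le C\rho_j^{3/2}+I_\gamma,\qquad I_\gamma=\int_\Gamma\int_{|b|\ge\rho_j^{-1/2}}|W|^2e^{-\rho_{j+1}^2b^2}\,db\,dx .$$
By Lemma 7 and Minkowski's inequality,
$$(\mathbb E_GI_\gamma^k)^{1/k}\le Cj^{C_1}e^{-A_j}/\rho_{j+1}\le Cj^{-8}.$$
Markov's inequality gives $\mathbb P_G(I_\gamma>eCj^{-8})\le e^{-j^2}$. This is summable over all $j$ and all $\gamma\in\mathcal S_j$. So almost surely, for all large $j$ and all $\gamma\in\mathcal S_j$, the $L^2$ norm is $O(j^{-4})$.

Since $|\theta_g|\le Cj^2$, both densities are carried, up to negligible tails, by a set of measure $O(j^2)$. By the Cauchy–Schwarz inequality,
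$$\|f_{\rho_j}-f_{\rho_{j+1}}\|_{L^1}=O(j^{-3}).$$
We can therefore couple so that, outside an event of probability $O(j^{-3})$,
$$\Psi Y=\Psi Y',\qquad \theta_g(Y)-\rho_j\zeta=\theta_g(Y')-\rho_{j+1}\zeta'=:s,$$
and both Gaussian shifts have absolute value at most $1$. By (7), this gives (5) for every $\gamma\in\mathcal S_j$.

Now take a segment $\gamma$ from Proposition 5. Let $j_*$ be the least $j$ with $\rho_j<\varepsilon^{1/4}$. Round the endpoints of $\gamma$ to the grid $\rho_{j_*}^8\mathbb Z^3$, whose mesh is less than $\varepsilon^2$. Then $\gamma\in\mathcal S_j$ for all $j\ge j_*$, which settles these $j$.

For $j_0\le j<j_*$, we have $|\gamma|\le\rho_j^3$. Choose $u$ with $|\varphi_u\gamma|=\rho_j^3$. Let $\hat\gamma\in\mathcal S_j$ be the chord of $\varphi_u\gamma$, with its endpoints rounded. The two curves are within $O(\rho_j^6)$ of each other.

Slide $\varphi_uY$ along its weak stable surface to a point $\hat Y$ on the line of $\hat\gamma$. By (H2) and (H3), the law of $\hat Y$ is within $O(\rho_j^{3\beta})$ of the uniform law on $\hat\gamma$. Moreover, $\varphi_{u+v}Y\approx\hat Y$ for some $v=v(Y)=O(\rho_j^6)$. Shifting $\rho_j\zeta$ or $\rho_{j+1}\zeta$ by $v$ changes its law by $O(\rho_j^4)$. Finally, $\ell(Y,u+s)$ for $\gamma$ equals $\ell(\hat Y,s)$ for $\hat\gamma$ up to $O(1)$. So the coupling for $\hat\gamma$ transfers to $\gamma$, with total failure probability $O(j^{-3})\le j^{-2}$. ∎

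## 6. Proof of Theorem 1

Fix $G$ with the almost sure properties of Section 5. Fix $\eta>0$, and take $n$, $T$ and the segments $\gamma$ from Propositions 5 and 6. Time $t$ is measured from $n$, and $T\le t\le C_0L$. For $y\in\gamma$, define
$$\vartheta_1(y)=\inf\{u:\ell(y,u)\ge L\},\qquad \vartheta_2(y)=\vartheta_1(y)+\inf\{u:S(\varphi_{\vartheta_1(y)}y,u)\ge L\}.$$
We show that the distance to equilibrium is essentially $\mathbb P(\vartheta_2(Y)>t)$.

### The law of $\vartheta_2$

We have $\ell(Y,T)=O(1)$, and Lemma 4(a) applies to $\varphi_TY$. By the functional central limit theorem, in probability,
$$\vartheta_1-T=\frac L{\lambda_u}-\frac{U(\varphi_TY,L/\lambda_u)-L}{\lambda_u}+o(\sqrt L),$$
$$\vartheta_2-\vartheta_1=\frac L{\lambda_s}-\frac{S(\varphi_{T+L/\lambda_u}Y,L/\lambda_s)-L}{\lambda_s}+o(\sqrt L).$$
The two fluctuations come from disjoint time intervals. Divided by $\sqrt L$, they converge to independent normal variables with variances $\sigma_u^2/\lambda_u^3$ and $\sigma_s^2/\lambda_s^3$. Hence, uniformly in $x$ and $\gamma$,
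$$\mathbb P\big(n+\vartheta_2(Y)>t_N(x)+s\sigma\sqrt L+O(\log L)\big)\to\Phi(-s).\tag{9}$$

### Upper bound

We claim that, for a constant $C_2$,
$$\|\mathbb E\,\mathcal G_*(\varphi_{t+\rho\zeta}Y)-\pi_N^*\|\le\mathbb P(\vartheta_2(Y)>t-C_2\log L)+2\eta+o(1).\tag{10}$$

Let $j_1\le L$ be the least $j$ with $\rho_j\le\varepsilon$. Write $\rho\zeta$ as a Gaussian of standard deviation $\rho_{j_1}$ plus an independent remainder, and condition on the remainder. With probability $1-o(1)$ this changes $t$ by at most $1$. So we may assume $\rho=\rho_{j_1}$.

Glue the couplings $(\mathrm P_j)$, $j_0\le j<j_1$, to get pairs $(Y_j,\zeta_j)$ on one probability space. Put $Z_j(u)=\varphi_{u+\rho_j\zeta_j}Y_j$. Increase $j_0$, independently of $N$, so that outside an event of probability $\eta$ all these couplings succeed and all $|\rho_j\zeta_j|\le1$. We then have times $s_j$ with $Z_j(s_j)\approx Z_{j+1}(s_j)$. By (5),
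$$\ell(Y_j,s_j)-\ell(Y_j,s_{j-1})\ge\log j-O(1).$$
By (H1), this forces $s_j\ge s_{j-1}+1$ if $j_0$ is large.

Apply Lemma 4(b) to $\varphi_T\gamma$ with the fixed scale $\rho_{j_0}$. We can then glue on an orbit $Z_\infty(\cdot)$, with law $\mu$ at every time, such that $Z_{j_0}(T+T_0)\approx Z_\infty(T+T_0)$ outside an event of probability $\eta$.

Put $s^*=s_{j_1-1}$, which exceeds $T+T_0$ for large $N$. At time $s^*$, all these orbits lie on one strong stable curve. The distance along it from $Z_{j_1}$ to $Z_\infty$ is at most
$$C+\sum_jCe^{-c(s^*-s_j)}=O(1).$$
Also, $\ell(Y_{j_1},s^*)\le L+M\log L+O(1)$, so $s^*\le\vartheta_1(Y_{j_1})+C\log L$.

Suppose that $t\ge\vartheta_2(Y_{j_1})+C_2\log L-1$, with $C_2$ large. Then the increment of $S$ along this orbit over $[s^*,t]$ is at least $L+\log L$. By (H1), $|Z_{j_1}(t)-Z_\infty(t)|\le C\varepsilon/L$. By (1), the blurrings of these two points are within $o(1)$. This proves (10).

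Now take $K\supset K_0$, and a time $C\log N$ with $C$ large. By Proposition 5, (9) and (10), and since $\eta$ is arbitrary, the law at this time from every $x\in K\cap\mathbb L$ is within $o(1)$ of $\pi_N^*$. Averaging over $\pi_N$ gives
$$\|\pi_N-\pi_N^*\|\to0.\tag{11}$$

### Lower bound

Let $E_\gamma=\{y\in\gamma:\vartheta_2(y)>t+C_3\log L\}$, with $C_3$ large. Let $\mathcal A$ be the union, over the boundedly many $\gamma$, of the $\varepsilon L^2$-neighbourhoods of $\varphi_tE_\gamma$. By Proposition 5,
$$P_{n+t}(x,\mathcal A)\ge\min_\gamma\mathbb P(Y\in E_\gamma)-\eta-o(1).\tag{12}$$
We show that $\pi_N^*(\mathcal A)\to0$. It is enough to show that the $2\varepsilon L^2$-neighbourhood of each $\varphi_tE_\gamma$ has $\mu$-measure $o(1)$.

Suppose that $z\in\Lambda$, $y\in E_\gamma$ and $|z-\varphi_ty|\le2\varepsilon L^2$. Put
$$u=\big\lfloor\min\{t,\ \vartheta_1(y)-C_4\log L\}\big\rfloor\ge0 .$$
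If we choose first $C_4$ and then $C_3$ large, (H1) gives
$$\ell(y,u)\le L-5\log L,\qquad S(\varphi_uy,t-u)\le L-3\log L.\tag{13}$$

Let $\gamma^+$ be the concentric segment of three times the length of $\gamma$, and extend $\ell$ to it by the same formula. The local weak stable surface of $z$ meets $\varphi_t\gamma^+$ at a point $\varphi_ty'$, within $C\varepsilon L^2$ of $\varphi_ty$ along the curve. So for some $|v|\le C\varepsilon L^2$, the points $\varphi_vz$ and $\varphi_ty'$ are joined by a strong stable arc of length at most $C\varepsilon L^2$.

By (H2), (13) holds for $y'$ up to $O(1)$. Pulled back to time $u$, the arc therefore has length $O(1/L)$. Thus $\varphi_{u-t}z$ lies within flow time $C\varepsilon L^2$ of a local strong stable curve through the set
$$\varphi_u\{y'\in\gamma^+:\ell(y',u)\le L-5\log L+C\}.$$
This subset of a u-curve has total length at most $C\varepsilon^{-1}L^{-5}$. By (H3) and (H4), the possible positions of $\varphi_{u-t}z$ have $\mu$-measure at most
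$$C\varepsilon L^2\cdot\varepsilon^{-1}L^{-5}=CL^{-3}.$$
There are $O(L)$ values of $u$, and $\mu$ is invariant. So the neighbourhood has measure $O(L^{-2})$, and $\pi_N^*(\mathcal A)\to0$.

Take $n+t=t_N(x)+s\sigma\sqrt L$. Combining Proposition 5 with (9)–(12), and letting $\eta\to0$, proves Theorem 1. ∎

**Some time changes must be excluded.** Suppose the flow on $\Lambda$ is a suspension with constant roof $p$, as for Plykin's attractor suspended at constant angular speed. There is then a continuous $\Theta:B\to\mathbb R/p\mathbb Z$ with $\Theta\circ\varphi_t=\Theta+t$. Proposition 5 does not use genericity. It shows that $\Theta(X_t)=\Theta(x)+t+o(1)$ in probability, for $\tau_N(x)\le t\le C\log N$. Under $\pi_N$, the phase $\Theta$ is asymptotically uniform, since every limit law is rotation invariant. So the distance to equilibrium tends to $1$ at all such times.

**Diffusions.** The proof of Theorem 1 uses the chain only through Lemma 3. That lemma holds without rounding for $dX=F(X)\,dt+\varepsilon\,dB_t$, with $Q=I$. Indeed, Girsanov's formula bounds the relative entropy of the linearised equation with respect to the true one by $C\varepsilon^2N^{1/5}$. So Theorem 1 also holds for these diffusions.

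## 7. Proof of Theorem 2

**(a)** Iterating Lemma 3 shows that $P_t(x,\cdot)$ is within $o(1)$ of $\mathcal G(\varphi_tx,\Sigma_t)$ for $1\le t\le L^2$. By (2), $\Sigma_t\to\Sigma_\infty$ uniformly on $K$. At $t=L^2$ we have $\varphi_tx-z=o(\varepsilon)$, so $\pi_N$ is within $o(1)$ of $\mathcal G(z,\Sigma_\infty)$. The mesh of $\mathbb L$ is $o(\varepsilon)$, so rounding changes the distance between two such Gaussians by $o(1)$. The stated expression is the distance between two Gaussians with equal covariance.

**(b)** The phase $\Theta$ is $C^2$ and satisfies $\nabla\Theta\cdot F=1$. We first show that it diffuses, as in [GPS]. Applied to a local lift of $\Theta$, the generator gives
$$1+N^{-1}\big(\tfrac12\operatorname{tr}(Q\nabla^2\Theta)+o(1)\big).$$
The martingale part has jumps of size $O(1/N)$, and its predictable quadratic variation grows at rate $N^{-1}(\nabla\Theta^TQ\nabla\Theta+o(1))$. By the exponential fluid limit, time averages of continuous functions over $[0,sN]$ converge to their averages over the cycle. The martingale functional central limit theorem now shows that the lifted process $\Theta(X_{sN})-\Theta(x)-sN$ converges to a Brownian motion with variance $v$ and constant drift.

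Under $\pi_N$, the phase is asymptotically uniform. Lower semicontinuity of total variation gives the lower bound $f(s)$.

For the upper bound, we claim that if $x,x'\in K\cap\mathbb L$ and $\Theta(x)-\Theta(x')\to0$, then
$$\|P_{\delta N}(x,\cdot)-P_{\delta N}(x',\cdot)\|\to0\quad\text{for each }\delta>0.$$
Run independent copies. Their phase difference converges to a driftless Brownian motion started at $0$. With probability $1-o(1)$, it changes sign before time $\delta N/2$. At that moment the copies are at points $y,y'$ whose phases differ by $O(1/N)$.

Run for a further time $t=L^2$, and apply Lemma 3 repeatedly. The means $\varphi_ty$ and $\varphi_ty'$ differ by $O(1/N)$. In the splitting $\mathbb RF\oplus\ker d\Theta$, the derivative of the flow preserves the first coordinate and contracts the second summand exponentially. By (2), both covariances have first entry $vt+O(1)$ and bounded cross terms. Their remaining blocks are nondegenerate and agree up to $o(1)$. The claim follows from (1).

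At time $(s-\delta)N$, the convergence of the phase lets us couple the chain with a copy started from $\pi_N$, so that their phases are $o(1)$ apart with probability at least $1-f(s-\delta)-o(1)$. Apply the claim, and let $\delta\to0$. ∎
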